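# Scaling limits for tree-weighted maps of positive genus: Polyakov's measure on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random maps of genus $g\ge1$ weighted by their number of spanning trees. This is the $q=0$ case of the critical Fortuin–Kasteleyn model on a random map. We prove that the associated Riemann surface and its area measure converge in law as the number of edges tends to infinity. Given the limiting complex structure, the limiting measure is the unit-area Liouville measure with parameter $\gamma=\sqrt2$. On the torus we identify the limit completely: its modulus has density $6\sqrt2\,|\eta(\tau)|^6(\operatorname{Im}\tau)^{-1/2}$ on the modular fundamental domain. This is the law predicted by Polyakov's path integral at matter central charge $-2$.

## 1. Introduction

Fix $g\ge1$. Let $(M,e_0,T)$ be uniform among triples consisting of a map $M$ of genus $g$ with $n$ edges, an oriented root edge $e_0$, and a spanning tree $T$ of $M$. Let $U$ be the set of dual edges which do not cross $T$. In each corner of $M$, draw an edge from the vertex to the dual vertex of the face. These edges, together with $T$ and $U$, cut the surface into $2n$ triangles. Making the triangles equilateral gives a closed Riemann surface $\Sigma_n$. We write $\mu_n$ for its area measure, normalized to have mass one.

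This model is the $q=0$ member of the family of critical Fortuin–Kasteleyn (FK) maps. By the matrix-tree theorem, $M$ is weighted by the determinant of its Laplacian. It is therefore also the discrete version of Polyakov's random surface [Pol81] with matter central charge $\mathbf c=-2$.

In genus zero, the link between FK maps and Liouville quantum gravity (LQG) is now well understood. Sheffield [She16] proved that the encoding walk of the infinite map converges to a Brownian motion, and Gwynne and Sun [GS15] treated finite spherical maps. By mating of trees [DMS21], the limiting paths encode LQG surfaces. Convergence under uniformization was recently proved for $0<q<4$ in [OAI26a] and for tree-weighted maps by Holden and Yu [HY26]. See also [Hol26, OAI26b] for the Tutte embedding and for graph distances.

In positive genus the complex structure is itself random, and its law is the part of Polyakov's theory which the sphere cannot test. The predicted density is a product of three partition functions, for the matter, the Liouville field and the ghosts. On the torus, for determinant weights, it is proportional to
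$$\big(\sqrt{\operatorname{Im}\tau}\,|\eta(\tau)|^2\big)^{1-\mathbf c}\,\frac{d^2\tau}{(\operatorname{Im}\tau)^2},\tag{1.1}$$
where $\eta$ is Dedekind's function [GTW90]. Ambjørn, Barkley and Budd [ABB12] tested (1.1) numerically for $\mathbf c=0$ and $\mathbf c=-2$. The continuum measures were constructed, and conjectured to be limits of random maps, by David, Rhodes and Vargas [DRV16] for $g=1$ and by Guillarmou, Rhodes and Vargas [GRV19] for $g\ge2$. The closest rigorous result on random moduli is that of Ang, Remy and Sun [ARS22], who computed the modulus laws of continuum annuli. See also [DHTY26] for mating of trees on the annulus.

We prove the torus conjecture for tree-weighted maps. In every genus we prove that the limit exists and has the conjectured conditional law given its complex structure. For $g\ge2$ we describe the law of the complex structure by a welding, but we do not identify it with Polyakov's formula. We do not treat $q>0$.

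### 1.1. Notation and preliminaries

#### 1.1.1. Basic notation

Throughout, $\gamma=\sqrt2$ and $Q=2/\gamma+\gamma/2$. The unit disk is $\mathbb D$ and the unit circle is $\mathbb S$. We use probabilistic language for $\sigma$-finite measures.

The Gaussian free field (GFF) has covariance $-\log|z-z'|+O(1)$. The field of a quantum surface changes coordinates by $\phi\mapsto\phi\circ f+Q\log|f'|$. It is locally determined by its area measure [BSS23].

Let $\Sigma$ be a closed Riemann surface of genus $g$, with its unit-area metric of constant curvature. Let $h$ be the mean-zero GFF and let $M_h=\lim\epsilon^{\gamma^2/2}e^{\gamma h_\epsilon}\,d\mathrm{vol}$. The *Liouville field* $\mathrm{LF}_\Sigma$ is the law of $h+c$, where $c$ is sampled from $e^{(2g-2)Qc}dc$. In a chart where the metric is $e^{2\varsigma}|dz|^2$, it is represented by $h+c+Q\varsigma$.

This field has the *Markov property* in every coordinate disk $V$: it is the sum of a zero-boundary GFF on $V$ and an independent field which is harmonic in $V$. Conditioning on area one gives the *unit-area Liouville measure* of [DRV16, GRV19]. This is $M_h/M_h(\Sigma)$, with the law of $h$ weighted by $M_h(\Sigma)^{3-3g}$.

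Pairs $(\Sigma,\mu)$ are taken up to conformal isomorphism. We write $(\Sigma_n,\mu_n)\to(\Sigma,\mu)$ if there are quasiconformal homeomorphisms $F_n:\Sigma\to\Sigma_n$, with dilatations tending to $1$, such that $(F_n^{-1})_*\mu_n\to\mu$ weakly.

A closed set $K$ is *locally removable* if every homeomorphic embedding of an open set which is conformal off $K$ is conformal. Points and $\mathrm{SLE}_2$ arcs are locally removable [RS05, JS00]. The property is preserved by finite unions. By the measurable Riemann mapping theorem, it is also preserved by quasiconformal maps.

#### 1.1.2. Quantum disks

Let $\mathrm{QD}$ be the measure on unmarked quantum disks, normalized so that the boundary length has law $\ell^{-4}d\ell$. Let $\mathcal D(\ell)$ be $\ell^{-3}$ times the law of a quantum disk of boundary length $\ell$, rooted at a point which is uniform for quantum length. Changing $\ell$ amounts to adding a constant to the field. We use three known facts.

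**(D1) The field** [AHS24]. Mark a sample of $\mathrm{QD}$ by a point from hyperbolic area. Embed it in $\mathbb D$ with the mark at $0$ and a uniform rotation. The law of the field is then a constant times $\mathrm{LF}_{\mathbb D}$, the law of $h^0+\phi_0+c$. Here the three terms are independent, $h^0$ is a zero-boundary GFF, $c$ has law $e^{-Qc}dc$, and $\phi_0$ is the centered Gaussian harmonic function with covariance $-2\log|1-z\overline{z'}|$.

We write $P$ for the law of $\phi_0$, and identify harmonic functions with their boundary values. The boundary length measure depends only on $\phi_0+c$.

**(D2) Chords** [AHS23, AHS24]. Let $\mathcal C=\iint_{\mathbb S\times\mathbb S}|z-z'|^{-2}\,\mathrm{SLE}_2(z\to z')\,|dz|\,|dz'|$. This is a conformally invariant measure on chords. Cutting a sample of $\mathrm{QD}\otimes\mathcal C$ along its chord gives two disks with law
$$c_0\iiint\mathcal D(a+s)\otimes\mathcal D(b+s)\,da\,db\,ds,\tag{1.2}$$
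glued by quantum length along arcs of length $s$.

This is the theorem that two disks of weight $2$ weld to a disk of weight $4$. The boundary insertions of a weight-$W$ disk have size $\gamma+(2-W)/\gamma$, which vanishes when $W=4$ and $\gamma=\sqrt2$. So the weight-$4$ disk is a multiple of $\mathrm{QD}$ with two points from $|z-z'|^{-2}|dz|\,|dz'|$.

**(D3) Mating of trees** [DMS21, AG21]. Times $s<t$ are *identified* by a function $L$ if $L_s=L_t=\inf_{[s,t]}L$. Let $\lambda$ be an independent space-filling $\mathrm{SLE}_8$ on a $\gamma$-quantum cone, parametrized by area. In suitable units of length, its boundary length process $(L,R)$ is a standard planar Brownian motion. The relation $\lambda(s)=\lambda(t)$ is generated by the identifications of $L$ and $R$.

The same description of $\lambda(s)=\lambda(t)$ holds for the space-filling $\mathrm{SLE}_8$ loop from the root of a sample of $\mathcal D(\ell)$. Its duration $a$ has density a constant times $\ell a^{-3}e^{-\ell^2/2a}$. Given $a$, the process $L$ is a Brownian excursion and $R$ is an independent first-passage bridge from $\ell$ to $0$. When $R_t$ is a running minimum, $\lambda(t)$ is the boundary point at length $\ell-R_t$ from the root.

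By local absolute continuity, a segment of this curve in the interior of the disk fills a curve-decorated surface which is the same function of the increments of $(L,R)$ as on the cone. Its boundary is locally removable.

#### 1.1.3. The planar scaling limit

Mullin's bijection [Mul67, She16] associates an infinite triangulation, and hence a Riemann surface $\Sigma_\infty$, with a two-sided simple random walk on $\mathbb Z^2$. Each step corresponds to a triangle. Horizontal steps trace the tree and vertical steps trace the dual tree. We always rescale time by $2n$ and space by $\sqrt n$.

We use the whole-plane case of the theorem of Holden and Yu in the following form. It is our only input from a recent preprint, and it is needed only in Section 5.

**Theorem 1.1** ([HY26]). *There are conformal embeddings $\varphi_n:\Sigma_\infty\to\mathbb C$ with the following properties. The path which at time $t$ is in the image of triangle number $\lceil2nt\rceil$ converges in law, locally uniformly, to the curve $\lambda$ on a $\gamma$-quantum cone. The largest diameter of an embedded triangle in a bounded time interval tends to zero in probability.*

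### 1.2. Statements of main results

**Theorem 1.2.** *Let $g=1$. Then $(\Sigma_n,\mu_n)$ converges in law to $(\mathbb C/(\mathbb Z+\tau\mathbb Z),\mu)$, where $\tau$ has law*
$$6\sqrt2\;\frac{|\eta(\tau)|^6}{\sqrt{\operatorname{Im}\tau}}\;d^2\tau\qquad\text{on }\{\operatorname{Im}\tau>0,\ |\operatorname{Re}\tau|\le\tfrac12,\ |\tau|\ge1\}.\tag{1.3}$$
*Given $\tau$, the measure $\mu$ has the law of $M_h$ normalized to mass one, where $h$ is the GFF on the flat torus.*

The law (1.3) is (1.1) with $\mathbf c=-2$.

**Theorem 1.3.** *For every $g\ge1$, the pair $(\Sigma_n,\mu_n)$ converges in law to a pair $(\Sigma,\mu)$, where $\Sigma$ is a closed Riemann surface of genus $g$. The limit is obtained by welding in pairs the sides of a quantum disk with $12g-6$ sides, as in Section 2. Given $\Sigma$, the measure $\mu$ is the unit-area Liouville measure.*

### 1.3. Outline

Cutting along the cycles of $U$ turns the map into a polygon. In Section 2 we weld the corresponding continuum polygon, and show by adding and erasing chords that its field is a Liouville field.

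Sections 3 and 4 compute the modulus for $g=1$. The torus is an annulus glued to itself. In Section 3 we glue this annulus to an independent disk instead, and find the law of the resulting conformal radius from boundary lengths. This use of boundary lengths is an idea from [AHS24, ARS22].

Section 4 contains the main argument. Gluing the annulus to a disk is a map from disks to disks, and the torus is read from its fixed point. Passing from an independent disk to the fixed point produces a Jacobian, which cancels a Gaussian determinant. The change of variables is in the spirit of Ramer's formula [Ram74] and the Atiyah–Bott fixed point formula. The relation between welding Jacobians and ghosts on the sphere is studied in [BJ25].

Section 5 proves that the discrete surfaces converge to the welded polygon. Section 6 sums over homology classes to obtain (1.3).

## 2. Welding a polygon

Let $\Gamma$ be a trivalent graph with labelled edges, drawn in a compact oriented surface. We assume that $\Gamma$ contains the boundary of the surface and that all its faces are disks. Define a measure $\mathcal W_\Gamma$ as follows. Sample the edge lengths from Lebesgue measure. For each face sample a disk from $\mathcal D(\text{perimeter})$, rooted at a corner. Glue the disks by quantum length. The choice of corners does not matter, since the roots are uniform.

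Suppose that the surface is closed of genus $g$ and that $\Gamma$ has one face. Then $\Gamma$ has $6g-3$ edges. Write $\Sigma$ for the glued surface and $G\subset\Sigma$ for the union of the edges. By (D3), conditionally on area one, the edge lengths have density proportional to
$$s\,e^{-2s^2},\qquad s=\text{the sum of the edge lengths}.\tag{2.1}$$
The limit in Theorem 1.3 is this conditioned surface, with $\Gamma$ uniform among one-face trivalent maps of genus $g$ with a marked side of an edge.

**Proposition 2.1.** *For such a $\Gamma$, almost every sample of $\mathcal W_\Gamma$ has a unique complex structure extending that of the face, and $G$ is locally removable. The field extends to $\Sigma$, and*
$$\mathcal W_\Gamma=\mathsf w(d\Sigma,dG)\,\mathrm{LF}_\Sigma(d\phi)$$
*for some measure $\mathsf w$.*

**Lemma 2.2.** *Let $\Gamma$ be any graph as in the first paragraph, and let $\Gamma'$ be obtained by drawing a new oriented edge across a face. Sample from $\mathcal W_\Gamma$, and sample a chord of this face from $\mathcal C$, restricted to the chords which produce $\Gamma'$. The result has law $c_0\mathcal W_{\Gamma'}$.*

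*Proof.* Add a root from quantum length to both sides of (D2) and disintegrate over the total boundary length $\ell$. By scaling the result holds for every $\ell$. It says that the two endpoints of the chord and its length $s$ are sampled from Lebesgue measure, and that the two pieces are then sampled from $c_0\mathcal D(a+s)\otimes\mathcal D(b+s)$. Passing from these variables and the old edge lengths to the edge lengths of $\Gamma'$ has Jacobian one. ∎

*Proof of Proposition 2.1.* **Step 1: patches.** We define three kinds of *patches*, using additional chords sampled successively from $\mathcal C$.

- The open face is a patch.
- On each side of an edge, draw a chord with both endpoints on that side, so that the two enclosed segments of the edge overlap. The two small faces and their common edge form a patch.
- Draw a chord across each of the three corners at a vertex. The three small faces and the tripod between them form a patch.

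Every point of $\Sigma$ lies in the patch for a set of chord systems of positive measure.

Let $\Gamma'$ be the graph with the additional chords. Let $\Gamma''$ be obtained from $\Gamma'$ by erasing the edges inside the patch $D'$. Then $\Gamma'$ is obtained from each of $\Gamma$ and $\Gamma''$ by adding chords, since a tripod consists of two successive chords. Lemma 2.2 therefore gives a second description of the enlarged measure:

$(*)$ Up to a constant, it is $\mathcal W_{\Gamma''}$ together with at most two successive $\mathcal C$-chords in the face $D'$.

**Step 2: complex structure.** By $(*)$, almost every patch is a quantum disk, in which $G$ consists of at most two $\mathrm{SLE}_2$ chords. These charts cover $\Sigma$. They are compatible off $G$, and hence everywhere by removability. Removability also gives uniqueness. The fields of two charts agree on their overlap because their area measures do.

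**Step 3: Markov property.** Choose a countable base of coordinate disks $V$, measurably in $(\Sigma,G)$, with coordinates extending past $\overline V$. Call $V$ *good* if $\overline V\subset D'$ for a set of chord systems of positive measure. This depends only on $(\Sigma,G)$, and the good disks cover $\Sigma$.

On the event that $V$ is good, weight the chord measure by a function of $\Sigma$ and the curves, so that it becomes a probability measure on systems with $\overline V\subset D'$. Now use $(*)$, and embed $D'$ in $\mathbb D$ using only its boundary length measure. Condition on the edge lengths and other faces of $\Gamma''$, on the harmonic part of the field in $D'$, and on the chords in $D'$. These data determine $\Sigma$, all the curves, and the weight. By (D1), what remains in $D'$ is a zero-boundary GFF. So the field has the Markov property in $V$, jointly with $(\Sigma,G)$.

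Disintegrate $\mathcal W_\Gamma$ over $(\Sigma,G)$. For almost every $(\Sigma,G)$ we obtain a $\sigma$-finite measure $\mathsf K$ on fields, which has the Markov property in finitely many disks covering $\Sigma$.

**Step 4: identification.** We first show that $\mathsf K\ll\mathrm{LF}_\Sigma$. Call an open set $O$ *regular* if absolute continuity holds for the restriction of the field to a neighborhood of each compact subset of $O$. Good disks are regular. In particular the field has traces on circles. We claim that $O\cup V$ is regular if $O$ is regular and $V$ is good.

Let $C\subset O\cup V$ be compact, and let $\chi\in C_c^\infty(O)$ equal $1$ near $C\setminus V$. Let $\phi^V$ be the zero-boundary part of $\phi$ in $V$. Split the harmonic part as $H_1+H_2$, the Poisson integrals of $\chi\phi|_{\partial V}$ and $(1-\chi)\phi|_{\partial V}$, extended by zero outside $V$.

Near $C$, the function $H_2$ agrees with an element of $H_0^1(V)$ determined by $\phi-\phi^V$. By the Cameron–Martin theorem, $\phi$ and $\phi-H_2$ have equivalent laws near $C$. Moreover, near $C$ the field $\phi-H_2$ is the sum of $\phi^V$ and an independent term determined by the field near $\operatorname{supp}\chi$. All of this holds under both $\mathsf K$ and $\mathrm{LF}_\Sigma$, which proves the claim. By induction $\Sigma$ is regular.

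Both measures have the Markov property in each disk $V$ of the cover. So the density $d\mathsf K/d\mathrm{LF}_\Sigma$ is invariant under adding an element of $C_c^\infty(V)$. By a partition of unity it is invariant under adding any smooth function. The zero-one law shows that it is constant. ∎

## 3. Gluing an annulus to an independent disk

Sample $s$ from Lebesgue measure and a disk from $\mathcal D(\ell+s+\ell'+s)$. Divide its boundary into arcs of these four lengths, and glue the two arcs of length $s$. Let $\mathcal A(\ell,\ell')$ be the law of the resulting annulus, with outer length $\ell$ and inner length $\ell'$. Its mass is $1/(4(\ell+\ell')^2)$. Thus
$$4\ell'\int_0^\infty\mathcal A(\ell,\ell')\,d\ell\tag{3.1}$$
is a probability measure. Under it, $X=\log(\ell/\ell')$ has density $\varrho(X)=e^X/(1+e^X)^2$.

The results needed later are Lemmas 3.1, 3.2 and 3.3.

### 3.1. The law of the interface

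**Lemma 3.1.** *Sample a field from $\mathrm{LF}_{\mathbb D}$, with boundary length $\ell'$. Sample an annulus from (3.1) and glue it around the disk with a uniform twist. The result is conformally a disk, and the interface is a locally removable Jordan curve in its interior.*

*Embed this disk in $\mathbb D$, fixing $0$, with a uniform rotation. Let $f:\mathbb D\to\mathbb D$ be the inclusion of the inner disk. The joint law of the new field and $f$ is $\mathrm{LF}_{\mathbb D}\otimes\rho$, for a measure $\rho$ which is invariant under precomposition with rotations.*

*Proof.* Let $\Gamma$ be the graph in a disk consisting of the boundary, an interior loop, and an edge joining them. Then
$$\mathcal W_\Gamma=\iint\mathcal A(\ell,\ell')\otimes\mathcal D(\ell')\,d\ell\,d\ell'.$$
Let $\Gamma'$ have a second edge from the loop to the boundary. One can also obtain $\Gamma'$ from an empty disk, by drawing a chord and then a second chord with both endpoints on the first.

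By (D2) and Lemma 2.2, the measure $\mathcal W_\Gamma$ with a $\mathcal C$-chord from the loop to the boundary is therefore a multiple of $\mathrm{QD}$ with two successive chords. The $\mathcal C$-mass of chords from the loop to the boundary is finite and positive, and depends only on the curves. Dividing by it shows that $\mathcal W_\Gamma$ is the product of $\mathrm{QD}$ and a conformally invariant measure on curves.

Now mark a point using the hyperbolic area of the inner face. This differs from the hyperbolic area of the whole disk by a factor which depends only on the curves and the point. Apply (D1) to the inner disk on one side of the identity and to the whole disk on the other. The factor $\ell'$ in (3.1) comes from the root of $\mathcal D(\ell')$. ∎

Put $t=-\log|f'(0)|$. Let $c_{\rm out}+\phi_0$ and $c_{\rm in}+\psi_0$ be the harmonic parts of the outer and inner fields, with $\phi_0(0)=\psi_0(0)=0$. By the Markov property,
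$$c_{\rm in}+\psi_0=c_{\rm out}+\phi_0\circ f+\zeta,\qquad\zeta=Q\log|f'|+\xi.$$
Here $\xi$ is the pullback by $f$ of the harmonic part of $h^0$ in $f(\mathbb D)$. Given $f$, the variable $\xi(0)$ is centered Gaussian with variance $t$.

We have $e^{-Qc_{\rm out}}=e^{-Qc_{\rm in}}e^{-Q^2t+Q\xi(0)}$. Factor out the measure $e^{-Qc_{\rm in}}dc_{\rm in}$ and put $c=c_{\rm out}-c_{\rm in}$. Since (3.1) has mass one, what remains is a probability measure $\mathbb P$. Lemma 3.1 gives two descriptions of it.

**(P1)** The field $\psi_0$ has law $P$. The annulus, scaled to have inner length one, is independent of $\psi_0$, and the twist is uniform.

**(P2)** The map $f$ has law $e^{-Q^2t/2}\rho(df)$. Given $f$, the field $\phi_0$ has law $P$, and $\zeta$ is an independent Gaussian field with the covariance of $\xi$ and with $\mathbb E[\zeta(0)\mid f]=0$. Finally,
$$\Psi:=\psi_0-c=\phi_0\circ f+\zeta.\tag{3.2}$$

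The mean of $\zeta(0)$ vanishes because the weight $e^{Q\xi(0)}$ shifts $\xi(0)$ by $Qt$. In particular, given $f$, the variable $c=-\zeta(0)$ is centered Gaussian with variance $t$.

**Lemma 3.2.** *Under $\mathbb P$, the angle $\arg f'(0)$ is uniform and independent of $t$. The density of $t$ is*
$$m(t)=\sqrt\pi\sum_{k\ge1\text{ odd}}(4\pi^2k^2-2t)\,t^{-5/2}e^{-\pi^2k^2/t}.\tag{3.3}$$
*Moreover $\mathbb E[(\pi t)^{-1/2}]=1/4$.*

*Proof.* The first statement follows from rotation invariance. Let $\Lambda$ denote the logarithm of the boundary length of a field. Then
$$X+\Lambda(\psi_0)=\tfrac\gamma2c+\Lambda(\phi_0).$$
The terms on the left are independent by (P1), and those on the right by (P2). Since $\Lambda(\psi_0)$ and $\Lambda(\phi_0)$ have the same law, we can cancel their characteristic functions near zero. This gives
$$\mathbb E\,e^{-s^2t/4}=\mathbb E\,e^{isX}=\frac{\pi s}{\sinh\pi s}$$
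for small $s$, and then for all real $s$ by analyticity. Hence $\mathbb E\,e^{-ut}=4\pi\sqrt u\sum_{k\ge1\text{ odd}}e^{-2\pi k\sqrt u}$, and termwise inversion gives (3.3).

We have also shown that $X$ and $\gamma c/2$ have the same law. Comparing their densities at zero gives the last statement. ∎

### 3.2. A Gaussian trace

Let $\mathcal X$ be the space of pairs $x=(\psi,u)$, where $\psi\in H^{-1}(\mathbb S)$ and $u:\mathbb S\to\mathbb R/\mathbb Z$ is a homeomorphism. We use the uniform topology for $u$.

The *state* of a boundary field is the element of $\mathcal X$ defined as follows. Add the constant which makes the length equal to one, and let $u$ be the parametrization by length, started from a uniform point. Let $\mathsf n$ be the law of the state of a sample of $P$.

Under $\mathbb P$, let $x=(\psi,u)$ and $y=(\phi,v)$ be the states of the inner and outer fields. Writing bars for means over $\mathbb S$, we have
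$$c=\tfrac2\gamma X+\bar\phi-\bar\psi.\tag{3.4}$$
Define $r\in(0,1)$ so that $\mathbb D\setminus\overline{f(\mathbb D)}$ is conformally equivalent to $\mathbb A_r=\{r<|z|<1\}$. For $|\omega|<1$ put
$$\Delta(\omega)=\prod_{j\ge1}|1-\omega^j|^2.$$

**Lemma 3.3.** *Given $(f,x)$, the pair $(y,X)$ almost surely has a density $K_{f,x}$ with respect to $\mathsf n(dy)\,dX$ which is continuous on $\mathcal X\times\mathbb R$. Given $(f,x,y)$, the variable $X$ is Gaussian with variance $\frac12\log(1/r)$. Finally,*
$$\mathbb E\big[K_{f,x}(x,0)\mid f\big]\le\frac{(\pi t)^{-1/2}}{\Delta(f'(0))}.\tag{3.5}$$

*Proof.* Fix $f$. Let $\mathsf N$ be the law of $\zeta$, and let $\mathcal H$ be its Cameron–Martin space. Thus $\mathcal H$ consists of the functions $H\circ f$, where $H\in H_0^1(\mathbb D)$ is harmonic in $f(\mathbb D)$. The norm is the least Dirichlet norm of such an $H$.

The constant $1$ belongs to $\mathcal H$ and has squared norm $1/\log(1/r)$. So in the variables $\Psi=\psi_0-c$ we can write $\mathsf N=\mathsf N^0(d\psi_0)\,p(c\mid\psi_0)\,dc$, where $p(\cdot\mid\psi_0)$ is a Gaussian density of variance $\log(1/r)$.

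Since $f(\mathbb D)$ is relatively compact in $\mathbb D$, the norms in $\mathcal H$ of $\operatorname{Re}f^j$ and $\operatorname{Im}f^j$ (the $j$th powers) decay exponentially. By (3.2), the conditional density of $\Psi$ given $\phi_0$, with respect to $\mathsf N$, is
$$E(\phi_0,\Psi)=\exp\Big(\langle\phi_0\circ f,\Psi-\mathbb E\zeta\rangle_{\mathcal H}-\tfrac12\|\phi_0\circ f\|_{\mathcal H}^2\Big).$$
We define the pairing by expanding $\phi_0$ in Fourier modes. By the exponential decay, for almost every $\psi_0$ the function
$$\kappa(\phi_0,c,\psi_0)=p(c\mid\psi_0)\,E(\phi_0,\psi_0-c)$$
is continuous in $(\phi_0,c)\in H^{-1}\times\mathbb R$.

The joint law of $(\phi_0,c,\psi_0)$ is $\kappa\,P(d\phi_0)\,dc\,\mathsf N^0(d\psi_0)$. With (3.4), this proves the first two statements, where $K_{f,x}=\frac2\gamma\kappa/\iint\kappa\,dP\,dc$. It also gives
$$\mathbb E\big[K_{f,x}(x,0)\mid f\big]=\frac2\gamma\int\kappa(\psi_0,0,\psi_0)\,\mathsf N^0(d\psi_0).$$

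Let $\Pi_N$ be the projection onto the modes $1\le|j|\le N$. The map $\Psi\mapsto\Psi-(\Pi_N\Psi)\circ f$ differs from the identity by an operator of finite rank with range in $\mathcal H$. It is triangular in the Taylor coefficients at $0$, so its determinant is $\Delta_N=\prod_{j\le N}|1-f'(0)^j|^2$. By the finite-dimensional Gaussian change of variables, it sends $\Delta_NE(\Pi_N\Psi,\Psi)\,\mathsf N(d\Psi)$ to $\mathsf N$. It also preserves $\Psi(0)$. Therefore, for almost every $c$,
$$\Delta_N\int\kappa(\Pi_N\psi_0,c,\psi_0)\,\mathsf N^0(d\psi_0)=(2\pi t)^{-1/2}e^{-c^2/2t}.$$
Let $N\to\infty$ and $c\to0$. Fatou's lemma gives (3.5). ∎

## 4. Gluing the annulus to itself

For $g=1$ the only one-face trivalent map is the theta graph, whose face is a hexagon with opposite sides identified. Gluing one pair of sides first gives
$$\mathcal W_\Gamma=\int_0^\infty\ell\,\mathcal A(\ell,\ell)\,d\ell,$$
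with the two boundary circles glued by a uniform twist. The integrand has mass $1/(16\ell)$, so this measure is scale invariant. Hence the complex structure has the same law whether we condition on area one or on $\ell=1$.

**Proposition 4.1.** *This torus is conformally equivalent to $\mathbb C^*/\omega^{\mathbb Z}$, where $\arg\omega$ is uniform and $-\log|\omega|$ is independent of it, with density $4m(t)(\pi t)^{-1/2}$.*

### 4.1. Reparametrizing the boundary

Let $\mathcal E$ be the real Sobolev space $H^{10}(\mathbb S)$. For $a\in\mathcal E$ with $a'>-1$, let $w_a(z)=ze^{ia(z)}$. Diffeomorphisms act continuously on $\mathcal X$ by
$$(\psi,u)\cdot w=(\psi\circ w+Q\log|w'|,\ u\circ w).$$

**Lemma 4.2.** *There is a positive function $\mathcal R(a,y)$, jointly continuous in $a$ and $y$, with the following property. If $a$ is analytic and $x$ has law $\mathsf n$, then $x\cdot w_a$ has law $\mathcal R(a,y)\,\mathsf n(dy)$.*

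*Proof.* The Cameron–Martin form of $P$ is a constant times $\iint\psi'(z)\psi'(z')\log|z-z'|$, with angular derivatives. Reparametrization changes it by a quadratic form whose kernel is a multiple of
$$\partial_\theta\partial_{\theta'}\log\left|\frac{w_a^{-1}(e^{i\theta})-w_a^{-1}(e^{i\theta'})}{e^{i\theta}-e^{i\theta'}}\right|.$$
This kernel is $C^4$ and depends continuously on $a$. So the form is continuous on $H^{-1}$ and of trace class. The shift $Q\log|w_a'|$ contributes a linear form which is continuous on $H^{-1}$. The usual formula for equivalent Gaussian measures [Bog98, Chapter 6] now gives a jointly continuous density for the field modulo constants.

By the coordinate change formula for boundary length, $x\cdot w_a$ is almost surely the state of its field, and its starting point is still uniform. ∎

Return to $\mathbb P$. Let $\iota:\mathbb A_r\to\mathbb D\setminus\overline{f(\mathbb D)}$ be a conformal map preserving $\mathbb S$, chosen with a uniform rotation. Put
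$$\alpha=\iota(1),\qquad\beta=u\circ f^{-1}\circ\iota|_{r\mathbb S},\qquad B=(r,\alpha,\beta),\qquad\hat y=y\cdot\iota|_{\mathbb S}.$$
Thus $\beta$ and $\hat y$ describe the two boundaries of the annulus in its own coordinate. The point $\alpha$ records the uniform rotation of the outer disk. By (P1),
$$(B,\hat y,X)\text{ is independent of }x,\quad\text{and }x\text{ has law }\mathsf n.\tag{4.1}$$

For general $B$ and $x=(\psi,u)$, a *welding* of $(B,x)$ is a pair of conformal maps $(f,\iota)$ with the following properties. They map $\mathbb D$ and $\mathbb A_r$ onto the two sides, within $\mathbb D$, of a locally removable Jordan curve. They satisfy $f(0)=0$, $\iota(1)=\alpha$, and $f=\iota\circ\beta^{-1}\circ u$ on $\mathbb S$.

A welding is unique if it exists, and it exists $\mathbb P$-almost surely. When it exists, define the analytic function $\sigma_B(x)$ by $\iota|_{\mathbb S}=w_{\sigma_B(x)}$, with value in $[0,2\pi)$ at $1$.

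**Lemma 4.3.** *For almost every $B$ there is a continuous function $k_B$ on $\operatorname{supp}\mathsf n\times\mathbb R$ with the following property. For $\mathsf n$-almost every $x$, with $a=\sigma_B(x)$ and $f$ the welding map,*
$$k_B(y,X)=\mathcal R(a,y)\,K_{f,x}(y\cdot w_a^{-1},X)\qquad\text{for all }(y,X).\tag{4.2}$$
*Under the measure $4\,\mathbb P(dB)\,k_B(y,0)\,\mathsf n(dy)$, with $y=(\phi,v)$, the pair $(B,v)$ has the law of the modulus and boundary parametrizations of a normalized sample of $\mathcal A(1,1)$. The rotations and starting points are uniform and independent.*

*Proof.* The pairs $(B,x)$ and $(f,x,\alpha)$ determine each other. Given $f$, the point $\alpha$ is independent of the fields. So by Lemmas 3.3 and 4.2, the right side of (4.2) is a continuous density for $(\hat y,X)$ given $(B,x)$. By (4.1) it does not depend on $x$. This proves the first statement.

Let $\mathsf L_X$ be the law of $(B,v)$ for a normalized sample of $\mathcal A(e^X,1)$. For almost every $X$, the $(B,v)$-marginal of
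$$\mathbb P(dB)\,k_B(y,X)\,\mathsf n(dy)\tag{4.3}$$
is $\varrho(X)\mathsf L_X$. We let $X\downarrow0$ along such values.

By Proposition 2.1, a sample of $\mathcal A(1,1)$ is a torus cut along a Jordan curve, so it is a nondegenerate annulus. Restrict to $s>\delta$ and slit it along the first $\delta$ units of its seam, starting from the outer boundary. By definition this gives $\mathcal A(1+2\delta,1)$. As $\delta\downarrow0$ the slit shrinks to a boundary point. The moduli converge, and the boundary parametrizations converge uniformly because the boundaries are uniformly locally connected. So $\mathsf L_X\to\mathsf L_0$ weakly.

By Lemma 3.3, the function $X\mapsto\int k_B(y,X)\,\mathsf n(dy)$ is a mixture of Gaussian densities of variance $\frac12\log(1/r)$. It is therefore continuous and bounded by $(\pi\log(1/r))^{-1/2}$. By Scheffé's lemma and dominated convergence, (4.3) is continuous in $X$, in total variation, on each set $\{r\le1-\epsilon\}$. Since $\varrho(0)=1/4$, the second statement follows. ∎

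### 4.2. The fixed point and its Jacobian

**Lemma 4.4.** *Suppose that $(B,y)$ has a welding, with $y=(\phi,v)$, and put $S(a)=\sigma_B(y\cdot w_a^{-1})$. There is an analytic $a_0$ with the following properties.*

1. *$S(a_0)=a_0$. Let $f$ be the welding map of $(B,y\cdot w_{a_0}^{-1})$ and let $\omega=f'(0)$. Gluing the two boundaries of $\mathbb A_r$ by $\beta^{-1}\circ v$ gives the torus $\mathbb C^*/\omega^{\mathbb Z}$.*
2. *$S$ is a smooth map from a neighborhood of $a_0$ in $\mathcal E$ to $H^{12}(\mathbb S)$. In particular its derivative is of trace class on $\mathcal E$.*
3. *$\det(1-DS(a_0))=\Delta(\omega)$.*

*Proof.* (1) Take copies $A_0,A_1,\dots$ of $\overline{\mathbb A_r}$. Glue the outer boundary of $A_{j+1}$ to the inner boundary of $A_j$ by $\beta^{-1}\circ v$. The welding of $(B,y)$ provides a conformal chart across each seam, in which the seam is locally removable.

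The glued surface is an annulus of infinite modulus. Identify it with $\overline{\mathbb D}\setminus\{0\}$ so that the point $1$ of $A_0$ goes to $\alpha$. Let $\iota$ be the embedding of $A_0$, and define $a_0$ by $\iota|_{\mathbb S}=w_{a_0}$. The shift $A_j\to A_{j+1}$ is a univalent map $f$ fixing $0$, and $(f,\iota)$ is a welding of $(B,y\cdot w_{a_0}^{-1})$. The torus is the space of orbits of $f$. By Koenigs' linearization theorem it is $\mathbb C^*/\omega^{\mathbb Z}$.

(2) For $a$ near $a_0$ put $b=(a-a_0)\circ w_{a_0}^{-1}$, so that $w_a=w_b\circ w_{a_0}$. Extend $w_b$ to $\mathbb D$ by $\hat w_b(z)=ze^{ib(z/|z|)}$. Its Beltrami coefficient is $-(z/\bar z)\,b'/(2+b')$, which depends analytically on $b$ as an element of $L^\infty$.

Let $\chi_b$ be the quasiconformal self-map of $\mathbb D$ which fixes $0$ and $\alpha$, has the Beltrami coefficient of $\hat w_b\circ f^{-1}$ in $f(\mathbb D)$, and has coefficient zero elsewhere. Then $(\chi_b\circ f\circ\hat w_b^{-1},\ \chi_b\circ\iota)$ is a welding of $(B,y\cdot w_a^{-1})$. Hence
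$$w_{S(a)}=\chi_b\circ w_{a_0}.$$
By reflection, $\chi_b$ is holomorphic in a fixed neighborhood of $\mathbb S$. By [AB60] it depends real-analytically on $b$ in the uniform norm there. Cauchy's estimates give (2).

(3) Let $Y=\frac d{d\epsilon}\chi_{\epsilon b}|_{\epsilon=0}$. On $\mathbb S$ write $Y(z)=iz\,\tilde b(z)$, with $\tilde b$ real. Then $DS(a_0)$ is conjugate to the operator $b\mapsto\tilde b$.

For a vector field $V$ write $f_*V=(f'V)\circ f^{-1}$. Let $V(z)=iz\,b(z/|z|)$. The field $Y$ is continuous and vanishes at $0$. It satisfies $\bar\partial Y=\bar\partial f_*V$ in $f(\mathbb D)$, and $\bar\partial Y=0$ elsewhere.

Suppose that $b$ is a real trigonometric polynomial, viewed as a Laurent polynomial, and put $\hat V(z)=iz\,b(z)$. Then $V-\hat V=O(1-|z|)$ near $\mathbb S$. Let $Y_1=f_*(V-\hat V)$, extended by zero outside $f(\mathbb D)$. Koebe's estimates give
$$(1-|z|)|f'(z)|\le4\operatorname{dist}(f(z),f(\mathbb S)),\qquad(1-|z|)\,|f''(z)/f'(z)|\le6.$$
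They show that $Y_1$ is Lipschitz near $f(\mathbb S)$. So $Y-Y_1$ is holomorphic in $\mathbb D\setminus\{0\}$. Near $0$ it equals $f_*\hat V$ plus a holomorphic function vanishing at $0$.

It follows that $\tilde b$ extends meromorphically to $\mathbb D$, with the same polar part as $f_*\hat V/(iz)$. Since $\tilde b$ is real on $\mathbb S$, it is a trigonometric polynomial. The term $z^{-j}$ of $b$ contributes $\omega^jz^{-j}$ plus poles of lower order. A constant $b$ gives $\tilde b=0$, because $\tilde b(\alpha)=0$.

Thus $b\mapsto\tilde b$ preserves the polynomials of degree at most $N$. It is block triangular there, and its $j$th block is multiplication by $\omega^j$ on $\mathbb C=\mathbb R^2$. Since the operator is of trace class, its Fredholm determinant is the limit of $\prod_{j\le N}|1-\omega^j|^2$. ∎

### 4.3. Proof of Proposition 4.1

Fix $B$ such that $(B,y)$ has a welding for $\mathsf n$-almost every $y$. By (4.1) this holds for almost every $B$. Let $a(y)$ and $\omega(y)$ be the quantities $a_0$ and $\omega$ of Lemma 4.4, and put $x(y)=y\cdot w_{a(y)}^{-1}$.

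**Lemma 4.5.** *For every measurable $H:\mathcal X\to[0,\infty]$,*
$$\int H(x(y))\,\frac{\mathcal R(a(y),y)}{\Delta(\omega(y))}\,\mathsf n(dy)\le\int H\,d\mathsf n.\tag{4.4}$$

*Proof.* It suffices to treat bounded continuous $H$. Let $\mathcal E_N$ be the trigonometric polynomials of degree at most $N$, and let $P_N$ be the orthogonal projection onto $\mathcal E_N$. Let $\delta_\epsilon$ be an approximate identity on $\mathcal E_N$.

Insert $1=\int_{\mathcal E_N}\delta_\epsilon(a-P_N\sigma_B(x))\,da$ in the right side of (4.4), and discard those $a$ for which $a'>-1$ fails. For each remaining $a$, substitute $y=x\cdot w_a$. Lemma 4.2 gives
$$\int H\,d\mathsf n\ge\int\mathsf n(dy)\int H(y\cdot w_a^{-1})\,\mathcal R(a,y)\,\delta_\epsilon\big(a-P_NS(a)\big)\,da,$$
where $S$ is the map of Lemma 4.4 for this $y$.

Fix $y$. By Lemma 4.4(2), $P_NS\to S$ in $C^1$ near $a(y)$. By Lemma 4.4(3), $1-DS(a(y))$ is invertible. So for large $N$ the map $P_NS$ has a fixed point $a_N\in\mathcal E_N$, and $a_N\to a(y)$. Moreover $P_NDS(a_N)\to DS(a(y))$ in trace norm. Hence
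$$J_N:=\det(1-P_NDS(a_N))\to\Delta(\omega(y)).$$

By the change of variables formula in $\mathcal E_N$, the lower limit of the inner integral as $\epsilon\to0$ is at least $H(y\cdot w_{a_N}^{-1})\,\mathcal R(a_N,y)/|J_N|$. Apply Fatou's lemma as $\epsilon\to0$, and again as $N\to\infty$. ∎

*Proof of Proposition 4.1.* By (4.4), the point $x(y)$ avoids any given $\mathsf n$-null set for almost every $y$. So we may take $x=x(y)$ in (4.2). Since $\sigma_B(x(y))=a(y)$, this gives
$$k_B(y,0)=\mathcal R(a(y),y)\,K_{f,x(y)}(x(y),0).$$

Let $F\ge0$ be measurable. Apply (4.4) to $H(x)=F(f'(0))\,\Delta(f'(0))\,K_{f,x}(x,0)$, where $f$ is the welding map of $(B,x)$. Integrate over $B$, and use (4.1) and (3.5):
$$\iint F(\omega(y))\,k_B(y,0)\,\mathsf n(dy)\,\mathbb P(dB)\le\mathbb E\big[F(f'(0))\,\Delta(f'(0))\,K_{f,x}(x,0)\big]\le\mathbb E\big[F(f'(0))\,(\pi t)^{-1/2}\big].$$

By Lemmas 4.3 and 4.4(1), the left side is one quarter of the expectation of $F(\omega)$ for our torus. For $F=1$, the right side is also $1/4$, by Lemma 3.2. Two ordered measures with the same finite mass are equal. The proposition now follows from Lemma 3.2. ∎

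## 5. Convergence of the complex structure

**Proposition 5.1.** *For every $g\ge1$, the pair $(\Sigma_n,\mu_n)$ converges in law to the unit-area welded polygon of Section 2.*

The idea is to realize a neighborhood of each edge of the polygon inside the infinite planar map, by folding the boundary.

### 5.1. The encoding walk

We use the higher-genus form of Mullin's bijection [WL72] and the decomposition of one-face maps in [CMS09].

The graph $U$ is a one-face map of genus $g$. Deleting leaves repeatedly gives its *core*. Erasing the vertices of degree two then gives its *scheme*. The scheme has $d\le6g-3$ edges, with equality exactly when it is trivalent. Let $k_1,\dots,k_d$ be the numbers of core edges in these edges, and let $k$ be their sum.

Mark a side of a scheme edge. Follow the tour of the $2n$ triangles around $T$, starting just after the end of the marked side. Record a step for each triangle:

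- $(1,0)$ or $(-1,0)$ at the first or second visit to an edge of $T$;
- $(0,1)$ or $(0,-1)$ at the first or second visit to an edge of $U$ outside the core;
- $(0,-1)$ at each visit to an edge of the core.

This gives a walk in the quadrant from $(0,2k)$ to $(0,0)$, whose second coordinate is positive before time $2n$. The *core steps* are those which take this coordinate to a new minimum. Conversely, any marked scheme, lengths $k_i\ge1$ and such a walk determine a unique marked pair $(M,T)$: one glues the triangles of matching steps, and pairs the core steps according to the scheme.

The number of these walks is
$$\sum_j\binom{2n}{2j}\frac1{j+1}\binom{2j}j\cdot\frac k{n-j}\binom{2n-2j}{n-j+k}.$$
By Stirling's formula it is asymptotic to a constant times $16^nkn^{-3}e^{-2k^2/n}$ when $k=O(\sqrt n)$. It is always at most $C16^nkn^{-3}e^{-k^2/(Cn)}$. So a marked scheme with $d$ edges contributes
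$$\asymp16^n\,n^{(d-5)/2}\tag{5.1}$$
configurations. Passing from marked sides to root edges reweights by a factor proportional to $1/d$. Hence the scheme is trivalent with probability tending to one, and it is then uniform among marked trivalent schemes.

We fix such a scheme from now on. The lengths $k_i/\sqrt n$ converge to the law (2.1). Given the number of horizontal steps, the walk is a uniform shuffle of a Dyck path and an independent first-passage bridge. By the classical invariance principles for these paths, the rescaled walk $Z^n$ converges, jointly with the lengths, to the process $Z=(L,R)$ of (D3) with duration one.

Let $(\Sigma,\mu)$ be the corresponding welded polygon and $\lambda:[0,1]\to\Sigma$ its space-filling curve. Note that $\lambda(0)=\lambda(1)$ is a vertex of $G$.

### 5.2. Joint convergence in the plane

**Lemma 5.2.** *In Theorem 1.1, let $((L,R),\lambda)$ be a subsequential joint limit of the rescaled walk and the embedded path. Then $(L,R)$ is almost surely the boundary length process of $\lambda$ or of its mirror image.*

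*Proof.* Let $(L',R')$ be the boundary length process of $\lambda$. For a planar Brownian motion, no time is a one-sided local minimum of both coordinates. This follows from the fact that independent Brownian zero sets do not meet. Also, the identification classes of one coordinate have at most three elements.

Call $(s,t)$ an *arch* of $L$ if $L_s=L_t<L_u$ for $s<u<t$, and similarly for $R$. An arch is a limit of pairs of times whose triangles share a vertex, so $\lambda(s)=\lambda(t)$. It is therefore identified by exactly one of $L'$ and $R'$, which we call its label. Crossing arches come from different coordinates and have different labels.

We claim that the crossing graph on arches is connected. Let $I$ be the union of the open intervals of one component. An arch with an endpoint in $I$ is contained in $\overline I$. By recurrence, $I$ is therefore not a half-line.

If $I=(a,b)$ were bounded, the same observation would give $\inf_{[a,t]}L=\inf_{[t,b]}L$ for all rational $t\in I$, and likewise for $R$. Then $a$ would be a one-sided minimum of both coordinates. So $I=\mathbb R$ for every component. A second component would then have to lie under a single arch of the first, which is impossible. This proves the claim.

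So, after possibly exchanging $L'$ and $R'$, all arches of $L$ have label $L'$ and all arches of $R$ have label $R'$. For rational $s<t$, the running-minimum times of $L$ in $[s,t]$ are then also running-minimum times of $L'$. The quantity $L_s-\inf_{[s,t]}L$ is a constant times the $\frac12$-dimensional Minkowski content of this set of times. Hence
$$L_s-\inf_{[s,t]}L\le L'_s-\inf_{[s,t]}L'.$$
The two sides have the same law, so they are equal. The same holds backward from $t$, so $L_t-L_s=L'_t-L'_s$. The argument for $R$ is identical. ∎

### 5.3. Planar charts

Fix an edge $e$ of the scheme. Consider the core steps between its two sides. If their number is odd, delete the middle one. The *fold time* is the time at which half of these steps have been completed. Change every core step up to the fold time from $(0,-1)$ to $(0,1)$. Call the result $Z^{n,e}$, and put $Z^{n,\varnothing}=Z^n$.

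When $Z^{n,e}$ is read by the planar bijection, the non-core steps are matched as before, and the two sides of $e$ are glued as in $\Sigma_n$. In the limit, $R_t$ is replaced by
$$R_t+2\min\Big(j,\ R_0-\inf_{[0,t]}R\Big),$$
where $j$ is the position of the fold on the boundary. The identifications of this function are those of $R$, together with the pairs of boundary times whose positions are symmetric about $j$.

For $\epsilon>0$, let $E_\epsilon$ be the event that $k\le\sqrt n/\epsilon$ and that all the rescaled fold times lie in $(2\epsilon,1-2\epsilon)$. Its limiting probability tends to one as $\epsilon\to0$.

**Lemma 5.3.** *Let $e$ be an edge or $\varnothing$. Restricted to $E_\epsilon$, the law of the steps of $Z^{n,e}$ during $[\epsilon,1-\epsilon]$ is at most $C_\epsilon$ times the law of simple random walk steps.*

*Proof.* We use the following standard bounds for a walk of order $n$ steps started at the origin. It stays in a half-plane with probability $O(n^{-1/2})$, and in a quadrant with probability $O(n^{-1})$. It stays in a quadrant and ends at a prescribed point with probability $O(n^{-2})$.

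Fix the middle steps, and let $p_0$ be their probability under simple random walk. Suppose that $e$ is an edge. There are $O(n^{(d-1)/2})$ choices for the lengths of the other edges. These determine the total displacement of $Z^{n,e}$ and whether a step was deleted. There are $O(n)$ choices for the fold time. Given these choices, $Z^{n,e}$ determines the configuration, since the changed steps are the upward vertical steps which are unmatched at the fold time.

The initial part of $Z^{n,e}$ stays in a quadrant based at its starting point. The reversed final part does the same, and its displacement is prescribed by the other parts. So the number of configurations is at most
$$C_\epsilon\,n^{(d-1)/2}\cdot n\cdot n^{-1}\cdot n^{-2}\cdot16^np_0=C_\epsilon16^nn^{(d-5)/2}p_0.$$

For $e=\varnothing$ there are $O(n^{d/2})$ choices of lengths, and the initial part stays in a half-plane. The count is at most $C_\epsilon n^{d/2}n^{-1/2}n^{-2}16^np_0$, which is the same bound. Divide by (5.1). ∎

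For each $e$ and each rational $\epsilon$, extend these middle steps in both directions by independent simple random walk steps. Embed the resulting infinite surface as in Theorem 1.1. By Lemma 5.3, on $E_\epsilon$ the joint laws of the walk and the embedded path are tight. Every subsequential limit is absolutely continuous with respect to a limit as in Lemma 5.2.

Given any sequence of values of $n$, we pass to a subsequence and a coupling in which the lengths, the walks and all these embedded paths converge almost surely. We also require the diameters of the embedded triangles to tend to zero.

Define $\pi_n:\Sigma_n\to\Sigma$ by sending triangle number $i$ to $\lambda(i/2n)$, with any convention on edges. A limit of pairs of times whose triangles share a vertex is identified by $L$, by $R$, or by the gluing of the boundary. So the oscillation of $\pi_n$ on the star of a vertex tends uniformly to zero. Also $(\pi_n)_*\mu_n\to\mu$.

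Let $\Sigma^\circ$ be $\Sigma$ with the vertices of $G$ removed. Until the last paragraph of this section, conformal maps are allowed to reverse orientation.

**Lemma 5.4.** *Almost surely, each point of $\Sigma^\circ$ has a neighborhood $O$ and a conformal coordinate $\vartheta$ on $O$ with the following property. For large $n$ there are conformal embeddings $\vartheta_n$ into $\mathbb C$ of a neighborhood of $\pi_n^{-1}(O)$, such that*
$$\sup_{\pi_n^{-1}(O)}|\vartheta_n-\vartheta\circ\pi_n|\to0.\tag{5.2}$$
*Their images eventually contain each compact subset of $\vartheta(O)$.*

*Proof.* Let $e$ be the edge containing the point, or $\varnothing$ if the point is in the open face. Take a small disk $O$ whose closure meets $G$ only in the interior of $e$. Choose $\epsilon$ so that $E_\epsilon$ holds for large $n$ and $\lambda([0,2\epsilon]\cup[1-2\epsilon,1])$ avoids $\overline O$.

For large $n$, every triangle meeting $\pi_n^{-1}(O)$ is a middle triangle. So are all triangles in the stars of its vertices. These triangles are glued in the same way in $\Sigma_n$ and in the infinite surface built from $Z^{n,e}$. We let $\vartheta_n$ be the restriction of the embedding of that surface.

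By Lemma 5.2 and the description of the folded process, the limiting planar path makes the same identifications as $\lambda$ on $\lambda^{-1}(\overline O)$. So on this set it equals $\vartheta\circ\lambda$, for a continuous injective $\vartheta$. This gives (5.2).

The image of $\vartheta_n$ is open and comes close to every point of $\vartheta(O)$, and its boundary is close to $\vartheta(\partial O)$. This proves the last statement.

It remains to see that $\vartheta$ is conformal. If $e=\varnothing$, cover $O$ by finitely many short segments of $\lambda$ with rational endpoints. By (D3), $\vartheta$ is conformal in their interiors, and their boundaries are locally removable.

If $e$ is an edge, compare $\vartheta$ on $O\setminus G$ with the charts just obtained. The transition maps are injective, and they are locally uniform limits of the discrete transition maps, which are conformal. So $\vartheta$ is conformal off $G$. By Proposition 2.1 it is conformal in $O$. ∎

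### 5.4. Proof of Proposition 5.1

Cover a compact subset of $\Sigma^\circ$ by finitely many charts from Lemma 5.4, and consider the local maps $\vartheta_n^{-1}\circ\vartheta$ into $\Sigma_n$. The discrete transition maps converge to the continuum ones, together with their derivatives by Cauchy's estimates. We can therefore interpolate between the local maps with cutoff functions, one chart at a time.

This produces smooth maps $F_n$ such that $\vartheta_n\circ F_n\to\vartheta$ in $C^1$ in every chart. Their dilatations tend to $1$, and $\pi_n\circ F_n\to\mathrm{id}$. The $C^1$ convergence and the last property show that $F_n$ is injective for large $n$. By a diagonal argument we may define $F_n$ outside shrinking disks around the vertices.

The image of $F_n$ already has genus $g$, so its complement in $\Sigma_n$ consists of one disk for each vertex. Fix a coordinate disk $\{|z|\le1\}$ around a vertex. The curve $F_n(\mathbb S)$ bounds a disk in $\Sigma_n$. Map this disk conformally onto $\mathbb D$, sending a point outside the image of $F_n$ to $0$.

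Composing with $F_n$ gives embeddings of annuli $\{\delta_n<|z|\le1\}$, with $\delta_n\to0$. They preserve $\mathbb S$, omit $0$, and have dilatation tending to $1$. By reflection they form a normal family. Every limit is a conformal embedding of $\mathbb C^*$ in itself which preserves $\mathbb S$ and its two sides, so it is a rotation or a reflection.

We may thus use the uniformizing map as one more chart, and interpolate on $\{1/4<|z|<1/2\}$. Doing this at each vertex gives homeomorphisms $F_n:\Sigma\to\Sigma_n$ with dilatation tending to $1$. They still satisfy $\pi_n\circ F_n\to\mathrm{id}$ locally uniformly on $\Sigma^\circ$. Since $\mu$ has no atoms and $(\pi_n)_*\mu_n\to\mu$, we get $(F_n^{-1})_*\mu_n\to\mu$.

This proves convergence in law modulo reversal of orientation. The laws of $(\Sigma_n,\mu_n)$ and $(\Sigma,\mu)$ are both invariant under this reversal, so Proposition 5.1 follows. ∎

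## 6. Conclusion of the proofs

### 6.1. Proof of Theorem 1.3

Proposition 5.1 gives the convergence. Conditioning the product formula of Proposition 2.1 on area one shows that, given $(\Sigma,G)$, the measure $\mu$ is the unit-area Liouville measure. ∎

### 6.2. Proof of Theorem 1.2

For $g=1$ the weight $M_h(\Sigma)^{3-3g}$ equals one, so only the law of $\tau$ remains. In this subsection $y=\operatorname{Im}\tau$.

Write $\omega=e^{2\pi i\tau}$ in Proposition 4.1, so that $t=2\pi y$. By (3.3), the density of $\tau$ on the strip $\{0\le\operatorname{Re}\tau<1\}$, with respect to $d^2\tau/y^2$, is
$$4\sqrt2\,y^{3/2}m(2\pi y)=\frac4\pi\sum_{k\ge1\text{ odd}}\Big(\frac{\pi k^2}y-1\Big)e^{-\pi k^2/2y}.$$

To project to the fundamental domain, we replace $1/y$ by $N_{a,b}=|a\tau+b|^2/y$ and sum over coprime pairs $(a,b)$ modulo sign. The positive odd multiples of coprime pairs are exactly the pairs outside $(2\mathbb Z)^2$. So the projected density is
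$$\mathcal P(\tau)=\frac2\pi\sum_{(a,b)\notin(2\mathbb Z)^2}(\pi N_{a,b}-1)\,e^{-\pi N_{a,b}/2}.\tag{6.1}$$

Let $\Theta(s)=\sum_{\mathbb Z^2}e^{-\pi sN_{a,b}}$. Poisson summation gives $\Theta(s)=s^{-1}\Theta(1/s)$. Hence $\Theta(\frac12)=2\Theta(2)$ and $\Theta'(\frac12)=-4\Theta(2)-8\Theta'(2)$. Subtracting the terms in $(2\mathbb Z)^2$, we find
$$\sum_{(a,b)\notin(2\mathbb Z)^2}e^{-\pi N_{a,b}/2}=\Theta(2),\qquad\sum_{(a,b)\notin(2\mathbb Z)^2}\pi N_{a,b}\,e^{-\pi N_{a,b}/2}=4\Theta(2)+12\Theta'(2).$$
Put $\Xi=\Theta(2)+4\Theta'(2)$. The sign $(-1)^{a+b+ab}$ is $+1$ exactly on $(2\mathbb Z)^2$, so
$$\mathcal P(\tau)=\frac6\pi\,\Xi,\qquad\sum_{\mathbb Z^2}(-1)^{a+b+ab}\,\pi N_{a,b}\,e^{-\pi N_{a,b}/2}=-4\,\Xi.\tag{6.2}$$

Let $\theta_1(z)=\sum_{j\in\mathbb Z+1/2}e^{i\pi j^2\tau+2\pi ij(z-1/2)}$ be the odd Jacobi theta function. Expand $|\theta_1(z)|^2$ as a double sum over $j$ and $j'$. Put $a=j-j'$ and apply Poisson summation in $(j+j')/2$. This gives
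$$\sqrt{2y}\,e^{-2\pi(\operatorname{Im}z)^2/y}\,|\theta_1(z)|^2=\sum_{\mathbb Z^2}(-1)^{a+b+ab}\,e^{-\pi N_{a,b}/2}\,e^{2\pi i\operatorname{Im}((a\tau+b)\bar z)/y}.$$

Take the Laplacian in $z$ at $0$. On the left use $\theta_1(0)=0$ and $|\theta_1'(0)|=2\pi|\eta(\tau)|^3$. On the right use (6.2). We obtain
$$16\pi^2\sqrt{2y}\,|\eta(\tau)|^6=\frac{16\pi}y\,\Xi.$$
Therefore $\mathcal P(\tau)=6\sqrt2\,y^{3/2}|\eta(\tau)|^6$. Multiplying by $d^2\tau/y^2$ gives (1.3). ∎
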